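\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\GG}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\rd}{\operatorname{rd}}

\title[Hilbert irreducibility for doubly exponential sequences]{Hilbert irreducibility for doubly exponential sequences and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B37, 12E25; Secondary 37P55, 11R45}

\begin{document}

\begin{abstract}
We prove a Hilbert irreducibility theorem for the ring generated by the sequences $\gamma(n)^{R(n)}$, where $\gamma$ is a rational function over a number field and $R$ is an integer linear recurrence. No dominant term is assumed. One application extends Zannier's solution of Pisot's $d$-th root conjecture to this ring, and so solves the arithmetic form of a problem of Guo, Sun and Wang on exponential polynomials of arbitrary order. Another shows that a Zariski dense orbit of a dominant self-morphism of $\GG_m^g$ does not lift to finitely many ramified covers.
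\end{abstract}

\maketitle

\section{Introduction}

Under the dictionary between Nevanlinna theory and Diophantine approximation, entire functions without zeros play the part of sequences of $S$-units, and exponential polynomials of order one play the part of linear recurrences. Pisot conjectured that a linear recurrence whose terms are all $d$-th powers in a number field is the $d$-th power of a linear recurrence. Zannier \cite{Z00} proved this, and Ferretti and Zannier \cite{FZ} replaced the equation $Y^d=b(n)$ by an arbitrary monic equation.

On the complex side, Guo, Sun and Wang obtained the $d$-th root theorem for exponential polynomials of every finite order \cite{GSW1}. In \cite{GSW2} they proved a truncated second main theorem for units of arbitrary growth. They also asked whether an entire root of a monic equation over the exponential polynomials of order at most $q$ is again such an exponential polynomial, and answered this when the discriminant is square-free; see also \cite[Problem 4]{HITW}. The arithmetic theorems quoted above cover only $q=1$. Translating the question back leads to the following.

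\begin{problem*}
Let $K$ be a number field. Let $F(n,Y)$ be a monic polynomial in $Y$ whose coefficients are sequences built from terms such as $\alpha^{n^q}$, or from faster ones such as $n^n$ and $\alpha^{2^n}$. If $F(n,Y)$ has a root in $K$ for every large $n$, does $F$ have a root that is a sequence of the same kind?
\end{problem*}

We identify sequences that agree for all large $n$. A \emph{progression} is a set $\{Mn+r:n\ge0\}$ with $M\ge1$ and $r\ge0$. An \emph{integer recurrence} is a sequence of integers that satisfies, for large $n$, a relation
\[
R(n+D)=c_1R(n+D-1)+\dots+c_DR(n),\qquad c_i\in\ZZ,\quad c_D\neq0 .
\]

\begin{definition}
Let $\cE_K$ be the $K$-algebra generated by the sequences $\gamma(n)^{R(n)}$, where $\gamma\in K(t)^*$ and $R$ is an integer recurrence. An \emph{exponential polynomial of order at most $q$} over $K$, where $q\ge1$, is a finite sum
\[
\sum_jP_j(n)\prod_i\alpha_i^{Q_{ij}(n)},
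\]
where $P_j\in K[t]$, $\alpha_i\in K^*$, and the $Q_{ij}$ are integer-valued polynomials of degree at most $q$.
\end{definition}

The ring $\cE_K$ contains all these exponential polynomials, as well as $n^n$ and $2^{2^n}$. For any linear recurrence $b$ with algebraic terms, it contains $b(n^2)$ and $b(2^n)$ once $K$ is large enough. Our main result says that, on suitable progressions, a polynomial over $\cE_K$ has no factorization other than those that hold identically.

\begin{theorem}\label{thm1}
Let $K$ be a number field and let $F\in\cE_K[Y]$ be monic. There is an integer $M\ge1$ such that, for each $0\le r<M$, there is a factorization
\[
F(Mn+r,Y)=G_1(n,Y)\cdots G_e(n,Y),\qquad G_i\in\cE_K[Y]\ \text{monic},
\]
with the following property. Every progression contains a progression on which all the polynomials $G_i(n,Y)$ are irreducible over $K$.
\end{theorem}

The first application answers the Problem.

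\begin{theorem}\label{thm2}
Let $F\in\cE_K[Y]$ be monic. Suppose that $F(n,Y)$ has a root in $K$ for all large $n$, or only for a set of $n$ that meets every progression. Then $F(g)=0$ for some $g\in\cE_K$.

If the coefficients of $F$ are exponential polynomials of order at most $q$ over $K$, then $g$ and $M\ge1$ can be chosen so that each sequence $g(Mn+r)$ is an exponential polynomial of order at most $q$ over $K$.
\end{theorem}

In particular, an element of $\cE_K$ whose terms are all $d$-th powers in $K$ is a $d$-th power in $\cE_K$.

The second application is dynamical. Corvaja \cite{C} and Zannier \cite{Z10} proved Hilbert irreducibility theorems for Zariski dense subgroups of tori; see \cite{CDJLZ} for abelian varieties and \cite{FJ} for a survey. Such theorems produce a progression, or a coset of finite index, of points that do not lift to a given ramified cover. An orbit such as $\{x^{2^n}\}$ is so sparse in the group it generates that it may miss that coset.

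\begin{theorem}\label{thm3}
Let $T=\GG_m^g$ over a number field $K$, let $\Phi:T\to T$ be a dominant morphism of $K$-varieties, and let $x\in T(K)$ have Zariski dense forward orbit. Let $\pi_j:Z_j\to T$ be finitely many finite surjective $K$-morphisms from normal, geometrically integral varieties, none of them \'etale. Then every progression contains a progression of integers $n$ for which
\[
\Phi^n(x)\notin\bigcup_j\pi_j(Z_j(K)).
\]
\end{theorem}

These results lie on the arithmetic side of the dictionary. They do not settle the conjecture of Vojta that motivates \cite{GSW2}. Nor do they give finiteness of the set of exceptional $n$, which Corvaja and Zannier \cite{CZ} obtain from the Subspace Theorem for power sums with a dominant root.

The starting point of our proof is Zannier's idea \cite{Z00,Z10} of making the sequence congruent, modulo a prime above $p$, to a torsion point of $\ell$-power order. We also use his cyclotomic irreducibility theorem, which builds on \cite{DZ}. When $R(n)=n$, one can prescribe $R(n)$ independently modulo the $\ell$-part of $p-1$ and modulo the rest of $p-1$. When $R(n)=2^n$ one cannot, because a prime factor $q\equiv1\pmod{\ell^j}$ of $p-1$ may tie the two conditions together. For fixed $j$, almost all primes $p$ have such a factor.

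The new step is to let $j$ grow while keeping $\log\log p=O(j)$. In that range such factors are rare, but the effective Chebotarev theorem still applies. We show that a proportion of the primes bounded below independently of $j$ has a usable Frobenius element, so that some of them survive the sieve.

Section \ref{prelim} collects the tools, and Section \ref{lemmas} contains three lemmas on which the argument rests. The three theorems are proved in Sections \ref{sec1}--\ref{sec3}.

\section{Preliminaries}\label{prelim}

\subsection{Recurrences}
Integer recurrences form a group under addition, and they are stable under the substitutions $n\mapsto Mn+r$. Finitely many of them, $R_1,\dots,R_m$, satisfy a common relation. Its companion matrix gives
\begin{equation}\label{matrix}
R_h(n)=e\,A^{n-n_*}v_h\qquad(n\ge n_*),
\end{equation}
where $A$ is a $D\times D$ integer matrix with $\det A\ne0$, $e$ is an integer row vector, and the $v_h$ are integer column vectors.

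\begin{lemma}\label{period}
Let $q$ be a prime and $a\ge1$. There is an integer $\Pi(q^a)$, equal to a power of $q$ times $\lcm(q-1,\dots,q^D-1)$, such that
\[
A^{n+\Pi(q^a)}\equiv A^n\pmod{q^a}
\]
for all $n\ge Da$. If $q\nmid\det A$, this holds for all $n\ge0$.
\end{lemma}

\begin{proof}
The module $(\ZZ/q^a)^D$ has length $Da$. By Fitting's lemma it is the direct sum of a submodule killed by $A^{Da}$ and a submodule on which $A$ is invertible. The first is zero if $q\nmid\det A$, and the second is free of some rank $D'\le D$.

The kernel of $\mathrm{GL}_{D'}(\ZZ/q^a)\to\mathrm{GL}_{D'}(\mathbb F_q)$ is a $q$-group. In $\mathrm{GL}_{D'}(\mathbb F_q)$, unipotent elements have $q$-power order, and each eigenvalue of an element lies in a field $\mathbb F_{q^f}$ with $f\le D$. The lemma follows.
\end{proof}

The next lemma is Skolem's interpolation argument.

\begin{lemma}\label{adic}
Let $\ell$ be an odd prime, let $P\ge1$ satisfy $A^P\equiv I\pmod\ell$, and let $n_0\ge n_*$. Then $A^{P\ell^k}\equiv I\pmod{\ell^k}$ for all $k$. If $R$ is an integer combination of the $R_h$ that is not constant on $\{n_0+P\nu:\nu\ge0\}$, then there is a $C$ such that
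\[
v_\ell\bigl(R(n_0+P\ell^j)-R(n_0)\bigr)\le Cj\qquad\text{for all large }j.
\]
\end{lemma}

\begin{proof}
The first assertion follows from the binomial theorem. Since $A^{P\nu}=\exp(\nu\log A^P)$, the function $R(n_0+P\nu)-R(n_0)$ is given by a power series in $\nu$ that converges on $\ZZ_\ell$ and is not zero. If $c\nu^a$ is its lowest term, then its value at $\ell^j$ has valuation $v_\ell(c)+aj$ for large $j$.
\end{proof}

A \emph{free system} consists of multiplicatively independent $\gamma_1,\dots,\gamma_s\in K(t)^*$ and integer recurrences $R_1,\dots,R_m$, with $s,m\ge1$, such that no nontrivial rational combination of the $R_h$ is constant on a progression. It remains free after a substitution $n\mapsto Mn+r$. Given a free system, we put
\[
u(n)=\bigl(\gamma_i(n)^{R_h(n)}\bigr)_{i,h},\qquad X=(X_{ih})_{i,h},\qquad\cA=K(t)[X^{\pm1}].
\]
The ring $\cA$ is integrally closed, and $P\mapsto P(n,u(n))$ is a homomorphism $\cA\to\cE_K$. Powers and products of tuples are taken coordinatewise.

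\begin{lemma}\label{normal}
Let finitely many $f_j\in\cE_K$ and an integer $N\ge1$ be given. There is an $M$ such that, for each $0\le r<M$, there are a free system and elements $P_j\in\cA$ with
\[
f_j(Mn+r)=P_j\bigl(n,u(n)^N\bigr).
\]
Moreover, the following can be arranged.
\begin{enumerate}
\item[(a)] If the $f_j$ are exponential polynomials of order at most $q$, then $\gamma_i\in K^*$, the $R_h$ are integer-valued polynomials of degree at most $q$, and $P_j\in K[t][X^{\pm1}]$.
\item[(b)] If each $f_j$ is a product of sequences $\alpha^{R(n)}$ with $\alpha\in K^*$, then each $P_j$ is a monomial in $X$ with coefficient in $K^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
List the bases $\gamma$ and the exponents $R$ that occur in the $f_j$, together with the base $2$ and the exponent $n$. In case (a), the polynomial coefficients are kept as coefficients and are not listed. The bases generate the product of a finite group of roots of unity and a free group with basis $\gamma_1,\dots,\gamma_s$.

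Let $\phi$ be the characteristic polynomial of a relation satisfied by all the exponents and by the constant $1$. Choose $M_1$ divisible by the order of every root of unity that is a ratio of two roots of $\phi$. By Lemma \ref{period}, we may also require that $\omega^{R(n)}$ be eventually constant on each class modulo $M_1$, for every exponent $R$ and every root of unity $\omega\in K$.

Fix a class modulo $M_1$ and substitute $n\mapsto M_1n+r_1$. Every rational combination of $1$ and the exponents now has the form $\sum_\beta p_\beta(n)\beta^n$, with polynomials $p_\beta$, where no ratio of two distinct $\beta$ is a root of unity. Such an expression vanishes on a progression only if every $p_\beta$ is zero. The exponents and $1$ generate a finitely generated group of sequences whose quotient by $\ZZ\cdot1$ is torsion-free. So this group has a basis $1,R_1,\dots,R_m$. The $\gamma_i$ and the $R_h$ form a free system, and each $f_j$ is a Laurent polynomial in the $\gamma_i(n)^{R_h(n)}$ over $K(t)$.

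Finally, choose $M_2$ such that, for every $r_1$, all the $R_h$ are eventually constant modulo $N$ on each class modulo $M_2$. On such a class we can write $R_h=\rho_h+NR_h'$, with $\rho_h\in\ZZ$ and $R'_h$ an integer recurrence. Then $\gamma_i^{R_h}=\gamma_i^{\rho_h}(\gamma_i^{R'_h})^N$, and the $\gamma_i$ and the $R'_h$ form a free system. Take $M=M_1M_2$. Assertions (a) and (b) are preserved at each step.
\end{proof}

\subsection{Covers of tori}
Let $\Omega$ be an algebraically closed field of characteristic zero. Following \cite{Z10}, we say that a monic irreducible $G\in\Omega[X^{\pm1}][Y]$ has \emph{property} (PB) if $G(X^a,Y)$ is irreducible for every $a\ge1$. Write $\Omega(X^{1/\infty})=\bigcup_a\Omega(X^{1/a})$.

\begin{lemma}\label{PB}
Let $G\in\Omega[X^{\pm1}][Y]$ be monic of degree $d$, and let $N$ be a multiple of $d!$.
\begin{enumerate}
\item[(a)] If $G(X^N,Y)$ is irreducible, then $G$ has property {\rm(PB)}.
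\item[(b)] The splitting field of $G(X^N,Y)$ over $\Omega(X)$ is linearly disjoint from $\Omega(X^{1/\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the splitting field of $G$. The field $L\cap\Omega(X^{1/\infty})$ is an abelian extension of $\Omega(X)$ of degree dividing $N$, so it lies in $\Omega(X^{1/N})$. Hence $G$ has the same Galois group over $\Omega(X^{1/N})$ as over $\Omega(X^{1/\infty})$. This gives both assertions.
\end{proof}

We call a monic $H\in\cA[Y]$ \emph{stable} if all its irreducible factors over $\Omega=\overline{K(t)}$ have property (PB).

Part (a) of the following theorem is \cite[Theorem 2.1]{Z10}, and part (b) is due to Laurent \cite{L}.

\begin{theorem}\label{cyclo}
Let $K_0$ be a number field, and let $\zeta$ range over the torsion points of the torus with coordinates $X$.
\begin{enumerate}
\item[(a)] Let $G\in K_0[X^{\pm1}][Y]$ be monic and absolutely irreducible, with property {\rm(PB)}. Then $G(\zeta,Y)$ is irreducible over $K_0(\mu_\infty)$ for all $\zeta$ outside a finite union of proper torsion cosets.
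\item[(b)] A nonzero element of $K_0[X^{\pm1}]$ is nonzero at all $\zeta$ outside a finite union of proper torsion cosets.
\end{enumerate}
\end{theorem}

Note that every proper torsion coset lies in the kernel of a nontrivial character.

The groups $K^*$ and $K(t)^*$ are free abelian modulo torsion. Therefore finitely many multiplicatively independent elements of either group are independent modulo $\ell$-th powers, for all large primes $\ell$. We use this in the following standard form of Kummer theory.

\begin{lemma}\label{kummer}
Let $\alpha_1,\dots,\alpha_s\in K^*$ be multiplicatively independent and let $\ell$ be a sufficiently large prime. For $k\ge1$ put
\[
K_k=K(\mu_{\ell^k}),\qquad E_k=K\bigl(\mu_{\ell^{2k}},\alpha_1^{1/\ell^k},\dots,\alpha_s^{1/\ell^k}\bigr).
\]
Then $E_k/K_k$ is abelian. For $\sigma\in\Gal(E_k/K_k)$, define $b\in\ZZ/\ell^k$ and $\kappa_i\in\mu_{\ell^k}$ by
\[
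\sigma(\omega)=\omega^{1+b\ell^k}\quad(\omega\in\mu_{\ell^{2k}}),\qquad\sigma(\alpha_i^{1/\ell^k})=\kappa_i\,\alpha_i^{1/\ell^k}.
\]
Then $\sigma\mapsto(b,\kappa_1,\dots,\kappa_s)$ is a bijection onto $\ZZ/\ell^k\times\mu_{\ell^k}^s$.
\end{lemma}

\begin{proof}
The extension is a compositum of abelian ones. Take $\ell$ odd and unramified in $K$, so that $[K_{2k}:K_k]=\ell^k$. If $\alpha\in K^*$ is not an $\ell$-th power, then $Y^\ell-\alpha$ is irreducible with a nonabelian splitting field, so it has no root in $K_{2k}$. Thus the $\alpha_i$ are independent modulo $\ell$-th powers in $K_{2k}$. Since every element of $\mu_{\ell^k}$ is an $\ell$-th power in $K_{2k}$, they generate a subgroup $(\ZZ/\ell^k)^s$ of $K_{2k}^*/K_{2k}^{*\ell^k}$. Hence $[E_k:K_{2k}]=\ell^{ks}$.
\end{proof}

\subsection{Distribution of primes}
We use the Brun--Titchmarsh inequality \cite{MV} in the form
\begin{equation}\label{BT}
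\pi(z;b,a)\ll\frac{z}{\varphi(b)\log(2z/b)}\qquad(z\ge b,\ \gcd(a,b)=1),
\end{equation}
with an absolute implied constant.

For a number field $L$, let $n_L$ be its degree, $d_L$ the absolute value of its discriminant, and $\rd(L)=d_L^{1/n_L}$. If $L$ is unramified outside a finite set $S$ of rational primes, then \cite[\S1.3]{S}
\begin{equation}\label{serre}
\log\rd(L)\le\sum_{p\in S}\log p+|S|\log n_L .
\end{equation}

\begin{theorem}[Lagarias--Odlyzko, Stark]\label{cheb}
Let $L/L_0$ be a Galois extension of number fields with group $\mathcal G$, and suppose that $L\ne\QQ$ is reached from $\QQ$ by a tower of normal extensions. Suppose that $n_L\le\Delta$ and $\rd(L)\le\Delta$, and put $x=\exp(\Delta^8)$. Let $\mathcal C\subset\mathcal G$ be stable under conjugation. Then the number of primes of $L_0$ of norm at most $x$, unramified in $L$, with Frobenius in $\mathcal C$ is
\[
(1+o(1))\frac{|\mathcal C|}{|\mathcal G|}\,\frac{x}{\log x},
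\]
where $o(1)\to0$ as $\Delta\to\infty$, uniformly in all the other data.
\end{theorem}

\begin{proof}
We may assume that $\mathcal C$ is one class. By \cite[Theorem 1.3]{LO}, if $\log x\ge10\,n_L(\log d_L)^2$, the count differs from $\frac{|\mathcal C|}{|\mathcal G|}\operatorname{Li}(x)$ by at most
\[
\frac{|\mathcal C|}{|\mathcal G|}\operatorname{Li}(x^{\beta})+c_1x\exp\bigl(-c_2\sqrt{(\log x)/n_L}\bigr).
\]
The first term is present only if $\zeta_L$ has an exceptional zero $\beta$. By Stark's theorem \cite{St}, as stated in \cite[Theorem 1.4]{LO}, the tower hypothesis gives
\[
1-\beta\ge\min\bigl\{(16\log d_L)^{-1},\,(c_3\rd(L))^{-1}\bigr\}.
\]
The constants $c_i>0$ are absolute. Here $\log d_L\le\Delta^2$, so the condition on $x$ holds for large $\Delta$, and $1-\beta\gg\Delta^{-2}$. The total error is therefore $\ll x\exp(-c\Delta^{7/2})$ with an absolute $c>0$, while the main term is $\gg x\Delta^{-9}$.
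\end{proof}

\section{Main Lemmas}\label{lemmas}

In this section we fix a free system and a monic, irreducible, stable polynomial $H\in\cA[Y]$ of degree $d\ge2$. The first lemma chooses a base point.

\begin{lemma}\label{base}
There are arbitrarily large integers $n_0$ with the following properties.
\begin{enumerate}
\item[(a)] The $\gamma_i^{\pm1}$ and the coefficients of $H$ are regular at $t=n_0$, and the numbers $\alpha_i=\gamma_i(n_0)$ are multiplicatively independent.
\item[(b)] Put $H_0(X,Y)=H(n_0,u(n_0)X,Y)$. There is a finite set $\cX$ of nontrivial characters of the torus with the following property. If $\ell$ is a sufficiently large prime, and $\zeta$ is a point of $\ell$-power order with $\chi(\zeta)\neq1$ for all $\chi\in\cX$, then $H_0(\zeta,Y)$ is irreducible over $K(\mu_{\ell^\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a prime $\varpi$ such that $\mu_\varpi\not\subset K$ and the $\gamma_i$ are independent modulo $\varpi$-th powers. Consider $H$ together with the polynomials $Y^\varpi-\prod_i\gamma_i^{a_i}$, where $0\le a_i<\varpi$ and not all $a_i$ are zero. They are irreducible over $K(t)$. By Hilbert's irreducibility theorem \cite[Chapter 9]{La}, they remain irreducible over $K$ at $t=n_0$ for infinitely many positive integers $n_0$. We discard those at which one of the functions in (a) has a pole.

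The $\alpha_i$ are then independent modulo $\varpi$-th powers. Suppose that $\prod\alpha_i^{a_i}=1$ is a nontrivial relation. Since $\mu_\varpi\not\subset K$, we may divide the exponents by $\varpi$ until they are not all divisible by $\varpi$. This is a contradiction, which proves (a).

Write $H$ as a product of irreducible factors $G_j$ over $\overline{K(t)}$. Each $G_j(t,X^{d!},Y)$ is irreducible. By the Bertini--Noether theorem it remains absolutely irreducible under all but finitely many specializations of $t$. We discard the finitely many exceptional $n_0$. By Lemma \ref{PB}(a), and because a translation of $X$ does not affect (PB), we have
\[
H_0=G_{0,1}\cdots G_{0,e},
\]
where each $G_{0,j}$ is monic and absolutely irreducible with property (PB). These factors are defined over a finite Galois extension $K_0/K$. As $H_0$ is irreducible over $K$, they are distinct and $\Gal(K_0/K)$ permutes them transitively.

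By Theorem \ref{cyclo} there is a finite set $\cX$ of nontrivial characters such that, for torsion points $\zeta$ outside their kernels, $H_0(\zeta,Y)$ has distinct roots and every $G_{0,j}(\zeta,Y)$ is irreducible over $K_0(\mu_\infty)$.

If $\ell$ is unramified in $K_0/\QQ$, then $K_0\cap K(\mu_{\ell^\infty})=K$. So, for $\zeta$ of $\ell$-power order, the absolute Galois group of $K(\mu_{\ell^\infty})$ permutes the $G_{0,j}(\zeta,Y)$ transitively. It is therefore transitive on the roots of $H_0(\zeta,Y)$.
\end{proof}

Fix such an $n_0$ and a large prime $\ell$, and let $K_k$ and $E_k$ be as in Lemma \ref{kummer}. Let $\tilde K$ be the normal closure of $K$ over $\QQ$. The second lemma bounds the fields to which we shall apply Theorem \ref{cheb}.

\begin{lemma}\label{size}
There is a constant $B\ge1$, independent of $k$ and $\zeta$, with the following property. Let $\zeta\in\mu_{\ell^k}^{sm}$ be such that $H_0(\zeta,Y)$ has distinct roots. Let $S_\zeta$ be its splitting field over $K_k$, and put $L_\zeta=\tilde KE_kS_\zeta$. Then:
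\begin{enumerate}
\item[(a)] $L_\zeta/K_k$ is Galois, and $L_\zeta$ is reached from $\QQ$ by a tower of normal extensions;
\item[(b)] $[L_\zeta:\QQ]\le\ell^{Bk}$ and $\rd(L_\zeta)\le\ell^{Bk}$;
\item[(c)] apart from at most $\ell^{Bk}$ primes of $K_k$, the polynomial $H_0(\zeta,Y)$ is integral and has separable reduction.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $L_\zeta$ is a compositum of Galois extensions of $K_k$, and $\QQ\subset\tilde K\subset\tilde KK_k\subset L_\zeta$ is a tower of normal extensions. The degree of $L_\zeta$ is at most $[\tilde K:\QQ]\,d!\,\ell^{(s+2)k}$. The field $\tilde KE_k$ is unramified outside a finite set of primes independent of $k$, so \eqref{serre} gives $\rd(\tilde KE_k)\le\ell^{O(k)}$.

Choose a positive integer $c$ such that $cH_0$ has algebraic integer coefficients, and put $f(Y)=c^dH_0(\zeta,Y/c)$. This polynomial is monic with integral coefficients, and all conjugates of its roots are bounded independently of $k$ and $\zeta$. When a root $\theta$ of $f$ is adjoined to a number field containing $K_k$, the relative different divides $f'(\theta)\neq0$. The root discriminant is therefore multiplied by at most a constant. Adjoining the $d$ roots in turn proves (b).

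The discriminant of $f$ is a nonzero integer of $K_k$ with bounded conjugates. So it has $O([K_k:\QQ])$ prime divisors, and so does $c$. This proves (c).
\end{proof}

The last lemma shows that few primes $p$ in our range have a harmful factor of $p-1$. Estimates of this type are familiar from the study of the iterates of Euler's function \cite{EGPS}. Call a prime $q$ \emph{$j$-bad} if $q^f\equiv1\pmod{\ell^j}$ for some $1\le f\le D$.

\begin{lemma}\label{sieve}
Fix an odd prime $\ell$, a real number $B\ge1$ and positive integers $C,D$. Put $k=(C+1)j$ and $x=\exp(\ell^{8Bk})$. The number of primes $p\le x$ such that $\ell^k\mid p-1$ and $p-1$ has a $j$-bad prime factor is
\[
o\Bigl(\frac{x}{\ell^k\log x}\Bigr)\qquad\text{as }j\to\infty.
\]
\end{lemma}

\begin{proof}
Put $y=x/\ell^k$, so that $\log y\sim\log x$ and $\log\log y\ll j$. The group $(\ZZ/\ell^j)^*$ is cyclic, so the $j$-bad primes lie in at most $D^2$ reduced classes modulo $\ell^j$. Each of them exceeds $\ell^{j/D}$. By \eqref{BT}, a $j$-bad prime $q\le y$ accounts for
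\[
\pi(x;\ell^kq,1)\ll\frac{y}{q\log(2y/q)}
\]
primes $p$, and larger $q$ account for none.

For $q\le\ell^{2j}$ we have $\log(2y/q)\gg\log y$. Summing $1/q$ over each residue class, we see that these $q$ contribute
\[
\ll\frac{y}{\log y}\Bigl(\ell^{-j/D}+\sum_{1\le i\le\ell^j}\frac1{i\ell^j}\Bigr)\ll\frac{y}{\log y}\bigl(\ell^{-j/D}+j\ell^{-j}\bigr).
\]

Put $I=\lceil\log_2y\rceil$. If $\ell^{2j}<2^i\le2^I$, then by \eqref{BT} the interval $(2^{i-1},2^i]$ contains $\ll2^i/(i\ell^j)$ primes that are $j$-bad. Each accounts for $\ll y\,2^{-i}/(I+1-i)$ primes $p$. So the remaining $q$ contribute
\[
\ll\frac y{\ell^j}\sum_{i=1}^I\frac1{i(I+1-i)}\ll\frac y{\ell^j}\cdot\frac{\log I}{I}\ll\frac y{\log y}\,j\ell^{-j}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec1}

The theorem will follow from a statement about roots.

\begin{theorem}\label{noroot}
Fix a free system, and let $H\in\cA[Y]$ be monic, irreducible and stable, of degree $d\ge2$. Then every progression contains a progression on which $H(n,u(n),Y)$ has no root in $K$.
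\end{theorem}

\begin{proof}
The hypotheses are preserved by the substitutions $n\mapsto Mn+r$, so it is enough to find one such progression. Write the $R_h$ in the form \eqref{matrix}.

\smallskip
\emph{Step 1. The constants.}
By \eqref{BT} there is an absolute constant $c_0$ such that
\begin{equation}\label{BT2}
\pi(x;\ell^kq^a,1)\le\frac{c_0\,x}{\ell^kq^a\log x}
\end{equation}
for distinct primes $\ell,q$ and $x\ge(\ell^kq^a)^2$. Choose $a_0\ge1$ with
\begin{equation}\label{a0}
c_0[K:\QQ]\sum_{q\mid\det A}q^{-a_0-1}<\frac1{8\,d!}.
\end{equation}
Next choose $n_0\ge n_*+Da_0$ by Lemma \ref{base}, and let $\alpha_i$, $H_0$ and $\cX$ be as there. Then choose an odd prime $\ell>d$, not dividing $\det A$, and large enough for Lemmas \ref{kummer} and \ref{base}. Let $B$ be as in Lemma \ref{size}, and let $P\ge1$ satisfy $A^P\equiv I\pmod\ell$.

For a large integer $j$, put
\[
n_1=n_0+P\ell^j,\qquad\delta_h=R_h(n_1)-R_h(n_0).
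\]
Write each $\chi\in\cX$ as $\prod X_{ih}^{c_{ih}}$, and choose an index $i(\chi)$ for which the row $(c_{i(\chi)h})_h$ is nonzero. The system is free, so $\sum_hc_{i(\chi)h}R_h$ is not constant on any progression. Lemma \ref{adic} gives a positive integer $C$ such that, for all large $j$,
\begin{equation}\label{val}
v_\ell\Bigl(\sum_hc_{i(\chi)h}\delta_h\Bigr)\le Cj\qquad(\chi\in\cX).
\end{equation}
Put $k=(C+1)j$ and $x=\exp(\ell^{8Bk})$. From now on only $j$ varies, and it tends to infinity.

\smallskip
\emph{Step 2. Half of the Kummer automorphisms give a usable torsion point.}
Let $\sigma\in\Gal(E_k/K_k)$ correspond to $(b,\kappa_1,\dots,\kappa_s)$ under Lemma \ref{kummer}. If $b$ is a unit, define $\xi_i\in\mu_{\ell^k}$ by $\xi_i^b=\kappa_i$, and put
\[
\zeta_\sigma=\bigl(\xi_i^{\delta_h}\bigr)_{i,h}.
\]
Call $\sigma$ \emph{good} if $b$ is a unit and $\chi(\zeta_\sigma)\ne1$ for all $\chi\in\cX$.

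For a fixed unit $b$, the tuple $(\xi_i)$ runs once over $\mu_{\ell^k}^s$. We have
\[
\chi(\zeta_\sigma)=\prod_i\xi_i^{\sum_hc_{ih}\delta_h}.
\]
Fix all the $\xi_i$ except $\xi_{i(\chi)}$. By \eqref{val}, at most $\ell^{Cj}$ of the $\ell^k$ values of $\xi_{i(\chi)}$ give $\chi(\zeta_\sigma)=1$. The proportion of good $\sigma$ is therefore at least
\[
(1-\ell^{-1})(1-|\cX|\ell^{-j})\ge\tfrac12 .
\]

\smallskip
\emph{Step 3. The choice of a prime.}
Let $\sigma$ be good and write $\zeta=\zeta_\sigma$. By Lemma \ref{base}, $H_0(\zeta,Y)$ is irreducible over $K_k$. A transitive group on $d\ge2$ letters contains an element without fixed points. Such elements therefore form a proportion at least $1/d!$ of $\Gal(S_\zeta/K_k)$.

The degree $[E_k:K_k]$ is a power of $\ell$, while $[S_\zeta:K_k]$ divides $d!$ and $\ell>d$. So the restriction map
\[
\Gal(L_\zeta/K_k)\longrightarrow\Gal(E_k/K_k)\times\Gal(S_\zeta/K_k)
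\]
is onto. Let $\mathcal C_\sigma$ be the set of elements that restrict to $\sigma$ on $E_k$ and fix no root of $H_0(\zeta,Y)$. It is stable under conjugation and has density at least $1/(d!\,[E_k:K_k])$.

By Lemma \ref{size}, Theorem \ref{cheb} applies to $L_\zeta/K_k$ and $\mathcal C_\sigma$, with $\Delta=\ell^{Bk}$. Different $\sigma$ give disjoint sets of primes. Summing over the good $\sigma$, we obtain at least
\begin{equation}\label{many}
\frac{x}{3\,d!\log x}
\end{equation}
primes $\fP$ of $K_k$ of norm at most $x$ whose Frobenius lies in $\mathcal C_\sigma$ for a good $\sigma$.

Write each of the $\gamma_i^{\pm1}$, and each coefficient of $H$ in $K(t)$, as a quotient of polynomials with integral coefficients whose denominator is nonzero at $n_0$. Discard $\fP$ in any of the following cases.
\begin{enumerate}
\item[(i)] Its norm is not a prime number.
\item[(ii)] It divides $\ell$ or the value at $n_0$ of one of these denominators, or it is exceptional for $\zeta_\sigma$ in Lemma \ref{size}(c).
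\end{enumerate}
At most $[K_k:\QQ]\sqrt x+\ell^{O(k)}=o(x/\log x)$ primes are discarded.

Each remaining $\fP$ has prime norm $p\equiv1\pmod{\ell^k}$, and at most $[K:\QQ]\ell^k$ of them lie over a given $p$. Discard $\fP$ also in the following cases.
\begin{enumerate}
\item[(iii)] $q^{a_0+1}\mid p-1$ for some prime $q\mid\det A$.
\item[(iv)] $p-1$ has a $j$-bad prime factor.
\end{enumerate}
By \eqref{BT2} and \eqref{a0}, case (iii) removes at most $x/(8\,d!\log x)$ primes. By Lemma \ref{sieve}, case (iv) removes $o(x/\log x)$. Comparing with \eqref{many}, we see that some prime survives when $j$ is large. Fix such a $j$, a surviving $\fP$, and the corresponding $\sigma$ and $p$.

The Frobenius of $\fP$ fixes no root of $H_0(\zeta_\sigma,Y)$, and the reduction of this polynomial is separable. Hence
\begin{equation}\label{nomod}
H_0(\zeta_\sigma,Y)\ \text{has no root modulo }\fP.
\end{equation}
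Write $p-1=\ell^kQ$. The Frobenius of $\fP$ in $E_k$ is $\sigma$. Its action on $\mu_{\ell^{2k}}$ gives $Q\equiv b\pmod{\ell^k}$, so $\ell\nmid Q$. Its action on $\alpha_i^{1/\ell^k}$ gives
\begin{equation}\label{symbol}
\alpha_i^Q\equiv\kappa_i=\xi_i^b=\xi_i^Q\pmod\fP .
\end{equation}

\smallskip
\emph{Step 4. The progression.}
Let $W$ be the least common multiple of $p$ and the periods $\Pi(q^a)$ of Lemma \ref{period}, taken over the prime powers $q^a$ that exactly divide $Q$. None of these $q$ is $j$-bad or equal to $\ell$, so $v_\ell(W)<j$. Let $W'$ be the part of $W$ prime to $\ell$. Consider the integers
\[
n=n_0+P\ell^j\nu,\qquad\nu\ge0,\quad\nu\equiv0\pmod{W'},\quad\nu\equiv1\pmod{\ell^k}.
\]
They form a progression, and they satisfy
\[
n\equiv n_0\pmod W,\qquad n\equiv n_1\pmod{P\ell^k}.
\]

If $q^a$ exactly divides $Q$, then either $q\nmid\det A$, or $a\le a_0$ and so $n_0-n_*\ge Da$. Lemma \ref{period} therefore applies to the first congruence, and Lemma \ref{adic} applies to the second. They give
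\[
R_h(n)-R_h(n_0)\equiv0\pmod Q,\qquad R_h(n)-R_h(n_0)\equiv\delta_h\pmod{\ell^k}.
\]
Since $n\equiv n_0\pmod p$, we also have $\gamma_i(n)\equiv\alpha_i\pmod\fP$. Together with \eqref{symbol}, this yields
\[
\gamma_i(n)^{R_h(n)}\equiv\alpha_i^{R_h(n_0)}\,\xi_i^{R_h(n)-R_h(n_0)}=\alpha_i^{R_h(n_0)}\,\xi_i^{\delta_h}\pmod\fP .
\]
In other words, $u(n)\equiv u(n_0)\zeta_\sigma\pmod\fP$. The monic polynomial $H(n,u(n),Y)$ is thus integral at $\fP$ and congruent to $H_0(\zeta_\sigma,Y)$. A root in $K$ would be integral at $\fP$, and would contradict \eqref{nomod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Lemma \ref{normal} to the coefficients of $F$, with $N=(\deg F)!$, and fix a class $r$ modulo $M$. We obtain a free system and a monic $\tilde F\in\cA[Y]$ such that
\[
F(Mn+r,Y)=F^\sharp(n,u(n),Y),\qquad\text{where }F^\sharp(t,X,Y)=\tilde F(t,X^N,Y).
\]
By Lemma \ref{PB}(b), every monic polynomial in $\cA[Y]$ whose roots lie in the splitting field of $F^\sharp$ is stable.

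Factor $F^\sharp$ into monic irreducible polynomials over $K(t,X)$. They lie in $\cA[Y]$ because $\cA$ is integrally closed. Their values at $(n,u(n))$ are the polynomials $G_i$ of the theorem.

Let $G$ be one of these irreducible factors, with roots $y_1,\dots,y_d$. For each nonempty proper subset $J\subset\{1,\dots,d\}$, some coefficient $\theta_J$ of $\prod_{i\in J}(Y-y_i)$ lies outside $K(t,X)$. Its minimal polynomial $H_J\in\cA[Y]$ is monic, irreducible and stable, of degree at least $2$.

For large $n$, evaluation at $(n,u(n))$ is defined on the $K$-algebra generated by the coefficients of $G$ and of the $H_J$. It extends to a homomorphism into $\overline K$ on the integral extension generated by the $y_i$. If $G(n,u(n),Y)$ has a proper monic factor over $K$, then this factor is the image of some $\prod_{i\in J}(Y-y_i)$. The image of $\theta_J$ is then a root of $H_J(n,u(n),Y)$ in $K$.

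Starting from any progression, apply Theorem \ref{noroot} in turn to the finitely many polynomials $H_J$ attached to all the factors $G$. This gives a progression inside it on which none of them has a root in $K$. On a tail of that progression all the $G_i(n,Y)$ are irreducible.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec2}

Take $M$ and the factorizations constructed in the proof of Theorem \ref{thm1}, and fix $r$. There is a progression on which the factorization of $F(Mn+r,Y)$ holds term by term and all its factors are irreducible over $K$. By hypothesis, $F(Mn+r,Y)$ has a root in $K$ for some $n$ in this progression. So one of the factors has degree one, and we obtain $g_r\in\cE_K$ with
\[
F(Mn+r,g_r(n))=0.
\]

Define $g$ by $g(Mn+r)=g_r(n)$. We check that $g\in\cE_K$. The indicator function $\mathbf 1_r$ of the class of $r$ is an integer recurrence, and $\mathbf 1_r=2^{\mathbf 1_r}-1$ lies in $\cE_K$. If $R$ is an integer recurrence, then so is the sequence equal to $R((n-r)/M)$ on the class of $r$ and to $0$ elsewhere. If $\gamma\in K(t)^*$, then also $\gamma((t-r)/M)\in K(t)^*$. Hence $g_r((n-r)/M)$ agrees on the class of $r$ with some $\tilde g_r\in\cE_K$, and $g=\sum_r\mathbf 1_r\tilde g_r$.

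Suppose finally that the coefficients of $F$ are exponential polynomials of order at most $q$. Choose the free system as in Lemma \ref{normal}(a). The coefficients of $F^\sharp$ then lie in the integrally closed ring $K[t][X^{\pm1}]$, and so does the root given by the linear factor. Its value $g_r$ at $(n,u(n))$ is an exponential polynomial of order at most $q$. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec3}

The units of $K[T]$ are the monomials with nonzero coefficients. So $\Phi$ is a translation composed with the endomorphism of $T$ defined by an integer matrix $\Lambda$, and $\det\Lambda\neq0$ because $\Phi$ is dominant. The entries of $\Lambda^n$ and of $I+\Lambda+\dots+\Lambda^{n-1}$ are integer recurrences. Therefore each coordinate of $x_n=\Phi^n(x)$ is a product of sequences $\alpha^{R(n)}$ with $\alpha\in K^*$.

The points $x_n$, for $n$ in any progression, are Zariski dense. Indeed, for a given modulus, the irreducibility of $T$ shows that this holds for some residue class. It then holds for every tail of every class, because $\Phi$ maps dense sets to dense sets.

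For each $j$, choose a regular function on $Z_j$ that generates $K(Z_j)$ over $K(T)$. Its minimal polynomial $F_j\in K[T][Y]$ is monic and absolutely irreducible. If $x_n\in\pi_j(Z_j(K))$, then $F_j(x_n,Y)$ has a root in $K$.

Apply Lemma \ref{normal}(b) to the coordinates of $x_n$, with $N=(\max_j\deg F_j)!$. Choose a class $r$ modulo $M$ that meets the given progression. For large $n$ we have
\[
x_{Mn+r}=\psi(u(n)),\qquad\psi(X)=\psi_0(X^N),
\]
where $\psi_0$ is a homomorphism from $T'=\GG_m^{sm}$ to $T$, followed by translation by a point of $T(K)$. The image of $\psi$ is closed and contains a dense set, so $\psi$ is onto. By Lemma \ref{PB}(b), the irreducible factors of $F_j(\psi(X),Y)$ in $\cA[Y]$ are stable.

We claim that none of these factors has degree one. Otherwise $F_j(\psi(X),Y)$ has a root in $K(t,X)$. This root is algebraic over $K(X)$, so it lies in $K(X)$. Thus $\overline K(Z_j)$ embeds in $\overline K(T')$ over $\overline K(T)$.

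Factor $\psi$ as $T'\to T''\to T$, where the first map is a quotient by a subtorus and the second is an isogeny followed by a translation. The field $\overline K(T'')$ is algebraically closed in $\overline K(T')$, so $\overline K(Z_j)\subset\overline K(T'')$. Over $\overline K$, the normal variety $Z_j$ is then an intermediate cover of the \'etale Galois cover $T''\to T$. So $\pi_j$ is \'etale, contrary to assumption. This proves the claim.

Now apply Theorem \ref{noroot} in turn to all the irreducible factors of all the $F_j(\psi(X),Y)$. We obtain a progression, contained in the given one, on which no $F_j(x_n,Y)$ has a root in $K$. For these $n$ the point $x_n$ lies in none of the sets $\pi_j(Z_j(K))$. \qed

\end{document}
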